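# Null controllability of coupled parabolic systems without geometric control conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study parabolic systems with fewer controls than equations in dimension $d\ge2$. Their null controllability from the boundary, or through a coupling located away from the control, has been known only in product geometries or under the geometric control condition of the wave equation. We prove it from arbitrarily small open sets, in arbitrarily small time, for large classes of analytic and polyhedral geometries.

Boundary null controllability is shown to be equivalent to the Fattorini–Hautus test in two settings: generic polyhedra, for every parabolic diffusion matrix, and domains with connected analytic boundary, for equal diffusivities. Cascade systems with disjoint polyhedral coupling regions are null controllable from any open set. Lions' insensitizing problem with disjoint control and observation regions is solvable when the observation region is a polyhedron, and is unsolvable in general.

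## 1. Introduction

Olive [28] considered systems that are null controllable up to finite dimensional spaces. He proved that such a system is null controllable if and only if it satisfies the Fattorini–Hautus test: no eigenfunction of the adjoint generator has zero observation. He also showed that its null controllable states are those annihilated by the unobservable generalized eigenvectors.

For coupled parabolic systems in several dimensions, the difficulty lies in the hypothesis, which concerns high frequencies. Simultaneous null controllability is singled out as a remaining issue in [28, §5.2.3]. The questions below are long-standing problems of the subject; see the survey [4].

Throughout, $\Omega\subset\mathbb R^d$, $d\ge2$, is a bounded connected Lipschitz domain with outward normal $\mathbf n$, and $\|\cdot\|$ is the norm of $L^2(\Omega)$. Let $(e_k,\lambda_k)$ be the orthonormal Dirichlet eigenpairs of $-\Delta$, and $\Pi_\Lambda$ the projection on the modes $\lambda_k\le\Lambda$. We assume the Lebeau–Robbiano inequality: for each ball $\mathcal B\Subset\Omega$,
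$$\|\Pi_\Lambda f\|\le Ce^{C\sqrt\Lambda}\|\Pi_\Lambda f\|_{L^2(\mathcal B)}.\tag{1.1}$$
It holds for $C^1$ domains, convex domains and Lipschitz polyhedra [8, Theorem 3]. By [8, Theorem 1 and Remark 2] and Duhamel's formula, it implies the following for $\kappa>0$, $0<t_2-t_1\le1$, and $\phi$ vanishing on $\partial\Omega$:
$$\|\phi(t_2)\|\le e^{C/(t_2-t_1)}\sup_{[t_1,t_2]}\big(\|\phi\|_{L^2(\mathcal B)}+\|\partial_t\phi-\kappa\Delta\phi\|\big).\tag{1.2}$$
A *polyhedron* is a nonempty bounded Lipschitz open set whose closure is a finite union of simplices.

### 1.1 Boundary control

Let $D,A$ be real $n\times n$ matrices with $D+D^T>0$, and let $B$ be a real matrix with $n$ rows. Let $\Gamma\subset\partial\Omega$ be nonempty and open. Consider
$$\partial_ty=D\Delta y+Ay\ \text{ in }\Omega,\qquad y=1_\Gamma Bu\ \text{ on }\partial\Omega,\qquad y(0)=y^0\in L^2(\Omega)^n,\tag{1.3}$$
with $u\in L^2((0,T)\times\Gamma)$. Solutions are defined by transposition, so $y_k=\int_\Omega ye_k$ solves
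$$y_k'=(A-\lambda_kD)y_k-DB\int_\Gamma u\,\partial_{\mathbf n}e_k.\tag{1.4}$$

To my knowledge, the best previous results are the following.

- For $d=1$ and $D=I$, null controllability is characterized in [16, 5]. With distinct diffusivities, a positive or infinite minimal time can occur even when the test holds [6].
- For $d\ge2$, there are results in cylinders and other product geometries [9, 11]. There are also results for special couplings when $\Gamma$ controls the wave equation [1, 2].
- For general $\Omega$ and $\Gamma$, only approximate controllability is known [18, 27], even for two equations in cascade.

A *face* is a connected open subset $\Sigma$ of $\partial\Omega$ contained in a hyperplane. It *has an edge of angle* $\alpha\in(0,2\pi)$ if, in some Euclidean coordinates $x=(r\cos\theta,r\sin\theta,x'')$ and near the origin,
$$\Omega=\{r>0,\ 0<\theta<\alpha\},\qquad \{r>0,\ \theta=0\}\subset\Sigma .$$
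Put
$$\mathcal R_k=\sum_{j=0}^{n-1}(A-\lambda_kD)^j\operatorname{Ran}(DB)\subset\mathbb R^n .$$

**Theorem A.** *Suppose that $\Gamma$ meets a face having an edge of angle $\alpha$, with*
$$\sin(2m\alpha)\ne0\qquad(1\le m<n).\tag{1.5}$$
*For every $T>0$, the state $y^0$ can be steered to zero in time $T$ if and only if $y^0_k\in\mathcal R_k$ for all $k$. Consequently the following are equivalent:*

1. *null controllability in some time;*
2. *null controllability in every time;*
3. *the Fattorini–Hautus test;*
4. *the Kalman condition $\mathcal R_k=\mathbb R^n$ for all $k$.*

The set $\Gamma$ may be far from the edge, and the rest of $\partial\Omega$ is unrestricted. Condition (1.5) excludes finitely many angles. So the theorem applies to every $\Gamma$ on a polyhedron whose dihedral angles avoid them, and, if $n=2$, to every $\Gamma$ on every triangle.

For example, under (1.5), any $n$ heat equations with distinct diffusivities are steered to zero simultaneously by one scalar boundary control, in any time. The arithmetic obstructions of dimension one disappear, and the criterion is the Kalman condition known for internal control [3, 24].

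The angle condition cannot be dropped. Take $\Omega=(0,\pi)^2$, $\Gamma\subset\{x_2=0\}$, $D=I$, $A=\operatorname{diag}(0,3)$ and $B=(1,1)^T$. The Kalman condition holds, but $\sin x_1\,(2\sin x_2,-\sin 2x_2)$ violates the test.

**Theorem B.** *Let $D=I$. Suppose that $\partial\Omega$ is real analytic and that $\Gamma$ meets each of its components. Then (1.3) is null controllable in every time if and only if the Fattorini–Hautus test holds.*

If $A$ has a single eigenvalue, as for cascades, the test is the Kalman condition for $(A,B)$ [27]. For the standard two-equation cascade, polyhedra need no angle condition.

**Theorem C.** *For every polyhedron $\Omega$ and every nonempty open $\Gamma\subset\partial\Omega$, the system*
$$\partial_ty_1=\Delta y_1,\qquad \partial_ty_2=\Delta y_2+y_1,\qquad (y_1,y_2)|_{\partial\Omega}=(1_\Gamma u,0)$$
*is null controllable in every time.*

### 1.2 Coupling away from the control

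Let $\omega\subset\Omega$ be nonempty and open, let $\kappa_j>0$, and let $a,a_j\in L^\infty(\Omega)$ be real. All equations here carry homogeneous Dirichlet conditions. The first problem is the null controllability of
$$\partial_ty_1=\kappa_1\Delta y_1+1_\omega u,\qquad \partial_ty_{j+1}=\kappa_{j+1}\Delta y_{j+1}+a_jy_j\quad(1\le j<n).\tag{1.6}$$

The second is due to Lions [23]. Let
$$\partial_ty-\Delta y=f+1_\omega u,\qquad y(0)=hy^0,\qquad J(h)=\tfrac12\int_0^T\!\!\int_\Omega a\,y^2 .\tag{1.7}$$
A control $u\in L^2$ is *insensitizing* if $J'(0)=0$ for all $y^0\in L^2(\Omega)$. The classical choice is $a=1_O$.

Both problems are solved when the couplings are bounded away from zero, with fixed signs, on a common open subset of $\omega$ [12, 17]. For disjoint regions, the approximate versions are treated in [18]. Null controllability has been obtained under geometric control conditions [1, 2, 29] and in essentially one-dimensional settings, where minimal times occur [7, 20]. I know of no previous exact insensitizing result for the multidimensional heat equation with disjoint regions.

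We say that $a$ *has an edge at* $x^0\in\Omega$ if, in some real analytic coordinates centered at $x^0$,
$$a=b\,x_1^{m_1}x_2^{m_2}\,1_K\quad\text{near }x^0 .$$
Here $b$ is analytic with $b(0)\neq0$, the exponents $m_1,m_2\ge0$ are integers, and $K$ is $\{x_1>0,x_2>0\}$ or the complement of its closure. The edge is *accessible from* $x^*$ if one component of $\Omega\setminus\operatorname{supp}a$ contains both $x^*$ and the complement of $\overline K$ near $x^0$.

If $O\Subset\Omega$ is a polyhedron, then $1_O$ has an edge accessible from any given $x^*\in\Omega\setminus\overline O$. To see this, let $U$ be the component of $\Omega\setminus\overline O$ containing $x^*$. The set $\partial U\cap\partial O$ is nonempty, open and closed in $\partial O$. It is thus a compact polyhedral hypersurface without boundary, so two of its facets meet at an angle other than $\pi$.

**Theorem D.** *Suppose there are $x^0\in\omega$ and $x^1,\dots,x^{n-1}\in\Omega$ such that each $a_j$ has an edge at $x^j$ accessible from $x^{j-1}$. Then (1.6) is null controllable in every time. This applies to $a_j=1_{O_j}$ for any polyhedra $O_j\Subset\Omega$ with pairwise disjoint closures and any $\omega$ disjoint from $O_1$.*

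There is no condition on the signs of the couplings or on the diffusivities.

**Theorem E.** *Suppose that $a$ has an edge accessible from a point of $\omega$; for instance, $a=1_O$ with $O\Subset\Omega$ any polyhedron disjoint from $\omega$. If $e^{t^{-\sigma}}f\in L^2((0,T)\times\Omega)$ for some $\sigma>1$, then an insensitizing control exists.*

Without an edge, both conclusions can fail.

**Theorem F.** *Let $\Omega=\{|x|<\pi\}\subset\mathbb R^3$, $O=\{|x|<R\}$ and $\omega=\Omega\setminus\overline O$. Fix $\kappa>0$ with $\kappa\ne1$. For $R$ in a dense $G_\delta$ subset of $(0,\pi)$ and every $T>0$:*

1. *System (1.6) with $n=2$, $(\kappa_1,\kappa_2)=(1,\kappa)$ and $a_1=1_O$ satisfies the Fattorini–Hautus test but is not null controllable in time $T$.*
2. *For $a=1_O$, some $f\in L^2$ vanishing outside $(T/4,T/2)\times\Omega$ has no insensitizing control.*

In Theorems A–D, the cost of control for $T\le1$ is at most $\exp(C_\sigma T^{-\sigma})$, for every $\sigma>1$. Two natural cases remain open: boundary control on general smooth non-analytic domains, and (1.6) with equal diffusivities and a general nonnegative coupling.

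### 1.3 Method

An edge makes the unobserved components of the adjoint state locally determined by the observed ones. We prove this with a stability estimate that is almost of Hölder type, which is enough for a Lebeau–Robbiano iteration.

The auxiliary variable in Section 2 is in the spirit of [19, 15], and the telescoping argument adapts [25]. Section 4 uses the energy levels of [1] and compactness–uniqueness as in [13, 28]. Section 6 is inspired by the principle that corners always scatter [10], and by its qualitative proofs through the Cauchy–Kovalevskaya theorem [14, 21]. The main new ingredients are the quantitative edge estimates, Propositions 3.1 and 6.1.

## 2. From local estimates to observability

Constants $C,c>0$ may change from line to line. They never depend on the solution or on the parameters $\tau,N,L$.

### 2.1 Small quantities

Consider a family of solutions, each with an observation $q\ge0$. A quantity $p\ge0$ is **small** (relative to $q$) if, for every $\beta\in(0,1)$, there is $L_0$ such that throughout the family
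$$L\ge L_0,\quad q\le e^{-L}\quad\Longrightarrow\quad p\le e^{-L^\beta}.$$
Finite sums, constant multiples and positive powers of small quantities are small. A quantity that is small relative to a small quantity is small.

A family of functions is *uniformly analytic* if each point has a complex neighborhood to which all its members extend holomorphically with a common bound. It is *small near a point* if its supremum on a fixed complex neighborhood of that point is small. Its derivatives are then small near that point too. We use three classical facts.

**(P) Propagation of smallness.** Let $U\subset\mathbb C^l$ be open and connected, let $U_0\subset U\cap\mathbb R^l$ be nonempty and open in $\mathbb R^l$, and let $U_1\Subset U$. Holomorphic functions on $U$ with $|f|\le1$ satisfy
$$\sup_{U_1}|f|\le C\|f\|_{L^2(U_0)}^c .$$
The same holds for Hilbert-valued functions, by taking scalar products. Hence a uniformly analytic family on a connected analytic manifold is small near every point as soon as its $L^2$ norm on one nonempty open set is small.

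**(R) Analytic regularity** [26]. An $L^2$-bounded family of solutions of a second order strongly elliptic system with analytic coefficients is uniformly analytic in the interior. It is also uniformly analytic up to any analytic piece of the boundary on which its members vanish.

**(CK) Cauchy–Kovalevskaya.** Fix a linear analytic noncharacteristic Cauchy problem. For data and right-hand side holomorphic in a fixed complex neighborhood, the solution is holomorphic in a fixed smaller one. It is bounded there by $C$ times their supremum norms.

### 2.2 Replacing time by an auxiliary variable

Fix a small $c_0>0$. For $0<\tau\le1$, put
$$I_\tau=[\tau/3,2\tau/3],\qquad Z_\tau=\{t\in\mathbb C:\operatorname{dist}(t,I_\tau)<2c_0\tau\}.$$
Let $\varphi$ solve a system with time-independent coefficients, and let $\mathcal O$ be a time-independent observation operator. Assume that $\varphi$ and $\mathcal O\varphi$ are holomorphic in $Z_\tau$, with $L^2$ norms at most $M$ and $M/\tau$ respectively. For $t_0\in I_\tau$, define
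$$\widehat\varphi(s)=\sum_{j\ge0}\frac{(-s^2)^j}{(2j)!}\,\partial_t^j\varphi(t_0).$$
Cauchy's estimates and the inequality $j!/(2j)!\le1/j!$ give
$$\|\widehat\varphi(s)\|\le e^{|s|^2/(c_0\tau)}\sup_{|t-t_0|\le c_0\tau}\|\varphi(t)\|.\tag{2.1}$$
Moreover $\widehat{\partial_t\varphi}=-\partial_s^2\widehat\varphi$. So $\widehat\varphi$ solves the *transformed system*, in which $\partial_t$ is replaced by $-\partial_s^2$.

Fix $S\ge2$. A solution $V$ of the transformed system is *normalized* if it is holomorphic for $|s|<S$ and $\|V(s)\|\le1$ there. From now on, smallness refers to normalized solutions and to
$$q(V)=\sup_{|s|\le1}\|\mathcal OV(s)\|_{L^2}.$$

**Lemma 2.1.** *Let $p$ be a seminorm that is bounded and small on normalized solutions. For every $\gamma>1$ there is $C$ such that, for all $t_0\in I_\tau$ and $N\ge1$,*
$$p(\widehat\varphi)\le e^{C/\tau}\big(e^{N^\gamma}\|\mathcal O\varphi\|_{L^2(I_\tau;L^2)}+e^{-N}M\big).\tag{2.2}$$

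*Proof.* Take $M=1$ and put $\varepsilon=\|\mathcal O\varphi\|_{L^2(I_\tau;L^2)}$. Applying (P) to $t\mapsto\tau\mathcal O\varphi(\tau t)$ gives
$$\|\mathcal O\varphi(t)\|_{L^2}\le C\tau^{-1}\varepsilon^c\qquad(|t-t_0|\le c_0\tau).$$
By (2.1), applied to $\varphi$ and to $\mathcal O\varphi$, the solution $V=e^{-C/\tau}\widehat\varphi$ is normalized and $q(V)\le\varepsilon^c$.

If $\varepsilon\le e^{-N^\gamma}$ and $N$ is large, smallness with $\beta>1/\gamma$ gives $p(V)\le e^{-N}$. In the other cases, (2.2) follows from $p(V)\le C$. ∎

**Lemma 2.2.** *Let $T\le1$ and $\varepsilon\ge0$, and let $E:[0,T]\to[0,\infty)$ be bounded. Suppose that for every $\gamma>1$,*
$$E(t+\tau)\le e^{C_\gamma/\tau}\big(e^{N^\gamma}\varepsilon+e^{-N}E(t)\big)\qquad(0\le t<t+\tau\le T,\ N\ge1).\tag{2.3}$$
*Then $E(T)\le\exp(C_\sigma T^{-\sigma})\,\varepsilon$ for every $\sigma>1$.*

*Proof.* Choose $\gamma\in(1,2)$ with $\gamma/(2-\gamma)=\sigma$. Put $l=1/(\gamma-1)>1$, $N_j=(\delta j)^l$ and $b_j=2N_j^\gamma$. For $\delta$ small, $b_{j+1}-b_j\le N_j/4$ for all $j\ge1$.

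Take $j_0=\lceil CT^{-1/(l-1)}\rceil$ with $C$ large. Then $N_{j_0}\ge4$, and we can choose $\tau_j\ge2C_\gamma/N_j$ with $\sum_{j\ge j_0}\tau_j=T$. Put $t_j=\sum_{i\ge j}\tau_i$. By (2.3),
$$E(t_j)\le e^{b_j}\varepsilon+e^{-N_j/2}E(t_{j+1}),$$
and hence
$$e^{-b_j}E(t_j)\le\varepsilon+\tfrac12e^{-b_{j+1}}E(t_{j+1}).$$
Since $E$ is bounded, iteration gives $E(T)\le2e^{b_{j_0}}\varepsilon$. Finally, $b_{j_0}\le CT^{-(l+1)/(l-1)}=CT^{-\sigma}$. ∎

## 3. Proof of Theorem A

Put $G=(DB)^T$. In Sections 3–5 we consider solutions of the adjoint system
$$\partial_t\varphi=D^T\Delta\varphi+A^T\varphi,\qquad\varphi|_{\partial\Omega}=0,$$
that involve finitely many modes $e_k$. By (1.4),
$$\langle y(T),\varphi(0)\rangle=\langle y^0,\varphi(T)\rangle-\int_0^T\!\!\int_\Gamma u(T-t)\cdot G\partial_{\mathbf n}\varphi(t).$$
By the Hahn–Banach theorem, $y^0$ can be steered to zero by a control of norm at most $C_T$ provided that
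$$|\langle y^0,\varphi(T)\rangle|\le C_T\|G\partial_{\mathbf n}\varphi\|_{L^2((0,T)\times\Gamma)}\quad\text{for all }\varphi.\tag{3.1}$$

Let $\Sigma$ be the face in the theorem. Choose a nonempty open $\Gamma_0\Subset\Gamma\cap\Sigma$, and set $\mathcal O\varphi=G\partial_{\mathbf n}\varphi|_{\Gamma_0}$. Local elliptic regularity gives $\|\mathcal O\varphi\|_{L^2}\le C\|\Delta\varphi\|$.

Since $D+D^T>0$, we have $|e^{t(A-\lambda D)^T}|\le Ce^{-c\lambda\tau}$ for $t\in Z_\tau$ and $\lambda>0$. So Section 2.2 applies with $M=C\|\varphi(0)\|$. The transformed system is strongly elliptic:
$$\partial_s^2V+D^T\Delta V+A^TV=0,\qquad V|_{\partial\Omega}=0.\tag{3.2}$$

**Proposition 3.1.** *Under the hypotheses of Theorem A, $GV$ is small near every point of $(-1,1)\times\Omega$.*

*Proof.* **Step 1: analyticity along the edge.** Put $w=(s,x'')$, and let $|w|$ be the maximum norm. A dilation of $(s,x)$ changes only $A$ and the constants. We may therefore assume that the wedge description of $\Omega$ holds for $r<2$, $|w|<2$. There, (3.2) reads
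$$(\partial_r^2+r^{-1}\partial_r+r^{-2}\partial_\theta^2)V=\mathcal QV,\qquad \mathcal Q=-(D^T)^{-1}(\partial_s^2+A^T)-\Delta_{x''}.$$

Derivatives in $w$ preserve the equation and the boundary condition, as one sees with difference quotients. Caccioppoli's inequality on $l+1$ nested cylinders bounds the $w$-derivatives of order $l$ by $C^{l+1}l!$, in the $H^1$ norm on the part of the wedge where $r<1$, $|w|<1$. Hence, for some $\rho_0\in(0,1/4)$, $V$ is a uniformly bounded holomorphic function of $w$ in the complex polydisc $|w|<4\rho_0$, with values in $H^1$ of the sector $\{r<1,\ 0<\theta<\alpha\}$.

Write
$$V=\sum_{j\ge1}v_j(r,w)\sin(\nu_j\theta),\qquad \nu_j=j\pi/\alpha .$$
Then $\int_0^1(|\partial_rv_j|^2+\nu_j^2r^{-2}|v_j|^2)\,r\,dr\le C$. This forces $\liminf_{r\to0}|v_j|=0$, so $|v_j|^2\le2\int_0^1|v_j||\partial_rv_j|\,dr\le C$. Cauchy's estimates now give
$$|\mathcal Q^mv_j(r,w)|\le C^{m+1}(m!)^2\qquad(0<r\le1,\ |w|<3\rho_0),\tag{3.3}$$
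uniformly in $j$.

**Step 2: a convergent expansion at the edge.** We claim that for some $R\in(0,1)$, and for $r<R$, $|w|<3\rho_0$,
$$v_j=\sum_{m\ge0}a_{jm}(w)\,r^{\nu_j+2m},\qquad a_{jm}=h_{jm}\mathcal Q^ma_{j0},\qquad |a_{jm}|\le CR^{-\nu_j-2m}.\tag{3.4}$$
Here $a_{j0}$ is holomorphic and $h_{jm}=\prod_{l=1}^m\big(4l(\nu_j+l)\big)^{-1}$.

Fix $j$ and $w$. Put $\nu=\nu_j$, $f_m=\mathcal Q^mv_j$ and $\mathcal L=\partial_r^2+r^{-1}\partial_r-\nu^2r^{-2}$, so that $\mathcal Lf_m=f_{m+1}$. Write $[f]_\mu=\sup_{0<r\le1}r^{-\mu}|f(r)|$. For bounded $f$,
$$[f]_\mu\le[f]_0+\frac{[\mathcal Lf]_{\mu-2}}{\nu^2-\mu^2}\quad(0<\mu<\nu),\qquad\quad [f]_\nu\le[f]_0+[\mathcal Lf]_{\nu-1}.\tag{3.5}$$
Both follow from the maximum principle, applied to $\operatorname{Re}\langle f,v\rangle$ for unit vectors $v$, and from $\mathcal Lr^\mu=(\mu^2-\nu^2)r^{\mu-2}$. For the first, the barrier is a multiple of $r^\mu$. For the second, it is $[f]_0r^\nu+[\mathcal Lf]_{\nu-1}(r^\nu-r^{\nu+1})$. In each case one adds $\epsilon r^{-\nu}$ and lets $\epsilon\to0$.

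Apply the second inequality to $f_m$. Then apply the first to $f_{m+l}$ with $\mu=\nu+1-2l$, for $1\le l<l_0:=\lceil(\nu+1)/2\rceil$. For these $l$ we have $\nu^2-\mu^2\ge(2l-1)^2\ge l^2$. For $l=l_0$ we have $\mu\le0$, so $[\,\cdot\,]_\mu\le[\,\cdot\,]_0$. Using (3.3) and $(m+l)!/(l-1)!\le4^{m+l}m!$, we obtain
$$[f_m]_\nu\le[f_m]_0+\sum_{l=1}^{l_0}\frac{[f_{m+l}]_0}{((l-1)!)^2}\le C^{\nu+m+1}(m!)^2.\tag{3.6}$$

The bounded functions $g_m=r^{-\nu}f_m$ satisfy $(r^{2\nu+1}g_m')'=r^{2\nu+1}g_{m+1}$. Therefore
$$g_m=g_m(0)+\mathcal Ig_{m+1},\qquad \mathcal Ig(r)=\int_0^rr_1^{-2\nu-1}\int_0^{r_1}r_2^{2\nu+1}g(r_2)\,dr_2\,dr_1 .$$
The limit $g_m(0)$ is uniform in $w$. So $a_{j0}:=g_0(0)$ is holomorphic and $g_m(0)=\mathcal Q^ma_{j0}$. The operator $\mathcal I$ is positive, and $\mathcal I^m1=h_{jm}r^{2m}\le r^{2m}/(m!)^2$. Iterating and using (3.6) proves (3.4).

**Step 3: continuing the observation around the edge.** Put $b_{jm}=\nu_jGa_{jm}$ and
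$$F_m(\xi,w)=\sum_{j\ge1}b_{jm}(w)\,e^{(\nu_j+2m)\xi},\qquad F=\sum_{m\ge0}F_m .$$
By (3.4), $F$ is holomorphic and uniformly bounded for $\operatorname{Re}\xi<\xi_0:=\log(R/2)$ and $|w|<3\rho_0$. For real arguments, it equals $-rG\partial_{\mathbf n}V$ at the point $r=e^\xi$ of $\Sigma$.

By (R) and (P), $G\partial_{\mathbf n}V$ is small near every point of $(-1,1)\times\Sigma$. By (P) again, the quantity
$$\varepsilon:=\sup\{|F(\xi,w)|:\ |\xi-\xi_0+2|\le1,\ |w|\le2\rho_0\}$$
is small.

Suppose that $\varepsilon\le e^{-L}$ with $L$ large. Compare the subharmonic function $\log|F|$ with the Green function of the half-plane. Outside the disc $|\xi-\xi_0+2|\le1$, this gives
$$\log|F(\xi,w)|\le C-\frac L{\log5}\log\left|\frac{\xi-\xi_0-2}{\xi-\xi_0+2}\right| .$$
Set $N=\lceil L\rceil$, $\delta=\rho_0/N$ and $r_*=c_1\delta$, where the small constant $c_1$ is chosen below. Then
$$|F(\log r_*+i\vartheta,w)|\le\varepsilon_1:=Ce^{-cL/\log L}\qquad(0\le\vartheta\le2n\alpha,\ |w|\le2\rho_0).\tag{3.7}$$

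**Step 4: separating the terms.** For $\rho\le2\rho_0$, let
$$X_m(\rho)=\sup_{|w|\le\rho}\Big(\sum_j|b_{jm}(w)|^2r_*^{2\nu_j+4m}\Big)^{1/2},\qquad X(\rho)=\sum_{m\ge0}X_m(\rho).$$
By (3.4), $X(2\rho_0)\le C$.

We first treat the terms with $m<n$. We have $F_m(\xi+2i\alpha,w)=e^{4im\alpha}F_m(\xi,w)$. By (1.5), the numbers $e^{4im\alpha}$, $0\le m<n$, are distinct. Inverting their Vandermonde matrix gives
$$\sum_{m<n}|F_m(\xi,w)|\le C\max_{0\le l<n}|F(\xi+2il\alpha,w)|+C\sum_{m\ge n}|F_m(\xi,w)| .$$
Take $\xi=\log r_*+i\vartheta$ and the $L^2$ norm over $0<\vartheta<2\alpha$. The functions $e^{i\nu_j\vartheta}$ are orthogonal on this interval. So (3.7) yields
$$\sum_{m<n}X_m(\rho)\le C\varepsilon_1+C\sum_{m\ge n}X_m(\rho).\tag{3.8}$$

For the terms with $m\ge n$, use the Cayley–Hamilton theorem over the commutative ring $\mathbb C[\partial_w]$. It gives $\mathcal Q^n=\sum_{l=1}^n\chi_l\mathcal Q^{n-l}$, where $\chi_l$ is a *scalar* differential operator of order at most $2l$. Since $\chi_l$ commutes with $G$,
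$$b_{jm}=\sum_{l=1}^n\frac{h_{jm}}{h_{j,m-l}}\,\chi_lb_{j,m-l}\qquad(m\ge n).$$
The ratios are at most one. Cauchy's estimates for $\ell^2$-valued functions give
$$X_m(\rho)\le C\sum_{l=1}^n(r_*/\delta)^{2l}X_{m-l}(\rho+\delta)\qquad(m\ge n).$$
Hence $\sum_{m\ge n}X_m(\rho)\le Cc_1^2X(\rho+\delta)$. Combining this with (3.8), and taking $c_1$ small enough, we get
$$X(\rho)\le C\varepsilon_1+\tfrac12X(\rho+\delta)\qquad(\rho_0\le\rho\le2\rho_0-\delta).$$
After $N$ iterations,
$$X(\rho_0)\le C\varepsilon_1+C2^{-N}\le Ce^{-cL/\log L}.$$

**Step 5: return to a fixed scale.** For $|w|\le\rho_0$, we now have
$$|Ga_{jm}(w)|\le Ce^{-cL/\log L}(CL)^{\nu_j+2m}.$$
Use this bound when $\nu_j+2m\le c'L/\log^2L$, with $c'$ small, and use (3.4) for the remaining terms. Summing gives
$$|GV|\le Ce^{-cL/\log^2L}\qquad(r\le R/2,\ |w|\le\rho_0).$$
So $GV$ is small on a fixed open set. The proposition follows from (R) and (P). ∎

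**Proof of Theorem A.** The space $\mathcal R_k$ is invariant under $A-\lambda_kD$ and contains $\operatorname{Ran}(DB)$. By (1.4), the condition $y_k^0\in\mathcal R_k$ is therefore necessary.

For sufficiency, let $Y=\{y:\ y_k\in\mathcal R_k\text{ for all }k\}$ and $E(t)=\operatorname{dist}(\varphi(t),Y^\perp)$. We verify (2.3) with $\varepsilon=\|\mathcal O\varphi\|_{L^2(0,T;L^2)}$. By translation we take $t=0$.

The space $Y^\perp$ is invariant under the adjoint evolution, and $G\varphi=0$ for $\varphi\in Y^\perp$. After subtracting a solution with values in $Y^\perp$, we may assume $\|\varphi(0)\|=E(0)$. The same invariance gives $E(\tau)\le CE(t_0)$, where $t_0=\tau/2$.

There is an integer $l$ such that, for all $k$ and $v$,
$$\operatorname{dist}(v,\mathcal R_k^\perp)\le C\lambda_k^l\sum_{j<n}\big|G\big((A-\lambda_kD)^T\big)^jv\big|.\tag{3.9}$$
Indeed, the matrix with blocks $G((A-\lambda D)^T)^j$, $j<n$, is polynomial in $\lambda$ and has kernel $\mathcal R_k^\perp$ at $\lambda_k$. A nonzero minor of maximal size bounds its least nonzero singular value below by $c\lambda^{-l}$ for large $\lambda$. Only finitely many $k$ remain.

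Fix a ball $\mathcal B\Subset\Omega$ and put
$$p(V)=\sum_{j<n}\|G\partial_s^{2j}V(0)\|_{L^2(\mathcal B)}.$$
This seminorm is small by Proposition 3.1, and $p(\widehat\varphi)=\sum_{j<n}\|G\partial_t^j\varphi(t_0)\|_{L^2(\mathcal B)}$. Apply (3.9) and (1.1) to the modes $\lambda_k\le\Lambda$, and use dissipation for the others. This gives
$$E(t_0)\le Ce^{C\sqrt\Lambda}\big(p(\widehat\varphi)+\tau^{-n}e^{-c\Lambda\tau}E(0)\big).$$
Choose $c\Lambda\tau=N$, so that $C\sqrt\Lambda\le N/2+C'/\tau$. By Lemma 2.1,
$$E(\tau)\le e^{C/\tau}\big(e^{N^\gamma+N/2}\varepsilon+e^{-N/2}E(0)\big).$$
Since $\gamma>1$ is arbitrary, replacing $N$ by $2N$ gives (2.3). Lemma 2.2 then proves (3.1) for $y^0\in Y$, with the announced cost.

It remains to identify the test. If $\mathcal R_k\neq\mathbb R^n$, the complexification of $\mathcal R_k^\perp$ contains an eigenvector $v$ of $(A-\lambda_kD)^T$, and $ve_k$ violates the test. Conversely, null controllability in some time always implies the test. ∎

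## 4. Proof of Theorem B

Only sufficiency needs proof, so assume the test. Applied to functions $ve_1$, it shows that $(A,B)$ satisfies the Kalman condition.

Let $\Box=\partial_s^2-\Delta$, with Dirichlet conditions. Let $\mathcal H^l$ be the space with norm $\|(-\Delta)^{l/2}f\|$. For functions of $(s,x)$, put
$$\mathcal E_l(f)^2=\|f(0)\|_{\mathcal H^l}^2+\|\partial_sf(0)\|_{\mathcal H^{l-1}}^2,\qquad |f|_S=\|\partial_{\mathbf n}f\|_{L^2((0,S)\times\partial\Omega)} .$$
We use two classical estimates [22]. First,
$$|f|_S\le C_S\big(\mathcal E_1(f)+\|\Box f\|_{L^1(0,S;L^2)}\big).$$
Second, for some $S_0$, all solutions of $\Box f=0$ satisfy $\mathcal E_1(f)\le C|f|_{S_0}$.

**Lemma 4.1.** *There is $S_1$ such that every solution of $\Box W=A^TW$ with finitely many modes satisfies $\mathcal E_{1-n}(W)\le C|B^TW|_{S_1}$.*

*Proof.* **The nilpotent case.** Let $g$ solve $\Box^ng=0$, with finitely many modes. Then $g=\sum_{j<n}s^jw_j$ with $\Box w_j=0$.

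Let $S_1\ge2S_0$ and $0\le s_0\le S_1/2$. On $(s_0,s_0+S_0)$ we have $|s^j-s_0^j|\le CS_1^{j-1}$. The scalar estimates and conservation of energy give
$$\mathcal E_1\Big(\sum_js_0^jw_j\Big)\le C|g|_{S_1}+\frac C{S_1}\sum_jS_1^j\,\mathcal E_1(w_j).$$
By Lagrange interpolation, the supremum of the left side over $s_0$ is at least $c\sum_jS_1^j\mathcal E_1(w_j)$. These constants do not depend on $S_1$, so the last term is absorbed for $S_1$ large. Since
$$\Box(s^jw_j)=2js^{j-1}\partial_sw_j+j(j-1)s^{j-2}w_j,$$
each application of $\Box$ costs one derivative. We conclude that
$$\sum_{j<n}\mathcal E_{1-j}(\Box^jg)\le C|g|_{S_1}.\tag{4.1}$$

**Compactness.** Let $f_j=B^T(A^T)^jW$, so that $\Box f_j=f_{j+1}$. Choose $g$ so that $\Box^jg$ and $f_j$ have the same Cauchy data for $j<n$. Then $\Box^n(f_0-g)=f_n$, with zero data. Successive energy estimates give
$$|f_0-g|_{S_1}\le C\sup_{[0,S_1]}\|f_n\|_{\mathcal H^{1-n}}\le C\mathcal E_{1-n}(W).$$
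With (4.1), this yields
$$\|W\|_{\mathcal X}:=\sum_{j<n}\mathcal E_{1-j}(f_j)\le C|f_0|_{S_1}+C\mathcal E_{1-n}(W).\tag{4.2}$$

Let $\mathcal X$ be the completion for this norm. The Kalman condition gives $\mathcal E_{2-n}(W)\le C\|W\|_{\mathcal X}$. Thus $\mathcal X$ is a space of solutions, and the last term of (4.2) is compact on it. The energy estimates for $f_{n-1},\dots,f_0$ show that translations in $s$ preserve $\mathcal X$ and that each $|f_0|_S$ is continuous on $\mathcal X$.

**Uniqueness.** By (4.2), the spaces $\{W\in\mathcal X:|f_0|_S=0\}$ are finite dimensional for $S\ge S_1$. They decrease with $S$, so they are eventually constant. The limit space is invariant under forward translations. If it were nonzero, it would contain a nonzero solution $e^{\mu s}\varphi(x)$, and $\varphi$ would violate the test.

After increasing $S_1$, the observation is therefore injective. Peetre's lemma (see [13, 28]) then removes the compact term from (4.2). ∎

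To prove Theorem B, use Section 2.2 with $S=S_1+2$ and $\mathcal O=B^T\partial_{\mathbf n}|_\Gamma$. By (R), $B^T\partial_{\mathbf n}V$ is uniformly analytic on $(-1,1)\times\partial\Omega$. Since $\Gamma$ meets each component, (P) shows that it is small near every point of $\{0\}\times\partial\Omega$.

As a function of $s$ with values in $L^2(\partial\Omega)$, it is holomorphic and uniformly bounded for $|s|<S_1+1$, by (3.2) and Cauchy's estimates. By (P), its supremum over $|s|\le S_1$ is small.

The function $W(s)=V(is)$ solves $\Box W=A^TW$. By Lemma 4.1, $p(V)=\|V(0)\|_{\mathcal H^{1-n}}$ is small. Parabolic smoothing gives
$$\|\varphi(\tau)\|\le C\tau^{-n}\|\varphi(\tau/2)\|_{\mathcal H^{1-n}}.$$
So Lemma 2.1 gives (2.3) for $E(t)=\|\varphi(t)\|$, and Lemma 2.2 gives (3.1). ∎

## 5. Proof of Theorem C

Choose a nonempty open $\Gamma_0\Subset\Gamma$ inside a face, and coordinates in which this face lies in $\{x_d=0\}$. Write $V=(\Phi,\Psi)$. System (3.2) becomes
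$$\Delta_{s,x}\Phi=-\Psi,\qquad\Delta_{s,x}\Psi=0,\qquad\Phi=\Psi=0\ \text{ on }\partial\Omega,$$
and the observation is $\partial_{\mathbf n}\Phi|_{\Gamma_0}$. Both functions extend across every face by odd reflection. In particular $\partial_{\mathbf n}^2\Phi=0$ on every face.

The key point is that
$$H=2\partial_d\Phi+x_d\Psi$$
is harmonic in $(s,x)$. Its Cauchy data on $\Gamma_0$ are $(2\partial_d\Phi,0)$. By (R), (P) and (CK), $H$ is small near a point of $\{0\}\times\Gamma_0$. By (P), it is then small near $(0,x)$ whenever $x$ lies in $\Omega$ or in a face.

Since $\int_{\partial\Omega}x_d\mathbf n_d=|\Omega|>0$, some face contains a point $x^1$ where $x_d\mathbf n_d\ne0$. Near this point write $\partial_d=\mathbf n_d\partial_{\mathbf n}+\partial_{\rm tan}$, where $\partial_{\rm tan}$ is a constant tangential derivative. On that face,
$$H=2\mathbf n_d\,\partial_{\mathbf n}\Phi,\qquad\partial_{\mathbf n}H=2\partial_{\rm tan}\partial_{\mathbf n}\Phi+x_d\,\partial_{\mathbf n}\Psi .$$
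The first identity shows that $\partial_{\mathbf n}\Phi$ is small near $(0,x^1)$. The second then shows the same for $\partial_{\mathbf n}\Psi$.

All Cauchy data of $V$ are thus small there. By (CK) and (P), $V$ is small near every point of $(-1,1)\times\Omega$. This gives the conclusion of Proposition 3.1. The rest of the proof of Theorem A applies, with $\mathcal R_k=\mathbb R^2$. ∎

## 6. Proofs of Theorems D and E

Let $P=\kappa\Delta\pm\partial_s^2$ and $Q=\kappa'\Delta+\partial_s^2$, with $\kappa,\kappa'>0$. Consider a bounded family of solutions of $Pf=0$, holomorphic near $s=0$ with values in $L^2(O)$ for an open set $O$. Such a family is uniformly analytic near $\{0\}\times O$. This follows from (R), applied on the real or the imaginary $s$-axis according to the sign in $P$.

**Proposition 6.1.** *Let $a$ have an edge at $x^0$ accessible from $x^*$. Consider normalized pairs satisfying*
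$$P\Phi=-a\Psi\ \text{ in }\Omega,\qquad Q\Psi=0\ \text{ in a fixed neighborhood of }x^0 .$$
*If $\Phi$ is small near $(0,x^*)$, then $\Psi$ is small near $(0,x^0)$.*

*Proof.* Work in the analytic coordinates of the edge. After a linear change of $(x_1,x_2)$, the corresponding $2\times2$ block of the principal symbol of $\Delta$ at the origin is the identity. Put
$$z=x_1+ix_2,\qquad \zeta=x_1-ix_2,\qquad w=(s,x_3,\dots,x_d).$$
We may assume $K=\{0<\arg z<\alpha\}$ with $\alpha\in(0,2\pi)\setminus\{\pi\}$. Its closed sides $\Sigma_1,\Sigma_2$ lie in the hyperplanes $\zeta=\eta_jz$, where $\eta_1=1$ and $\eta_2=\eta:=e^{-2i\alpha}\ne1$. After renaming,
$$-a=b\,\ell\,1_K,\qquad\ell=(\zeta-z)^{m_1}(\zeta-\eta z)^{m_2},\qquad b(0)\ne0 .$$

**Step 1: two continuations of $\Phi$.** The family $\Psi$ is uniformly analytic near the origin. For $j=1,2$, use (CK) to solve
$$PU_j=b\ell\Psi,\qquad U_j=\nabla U_j=0\ \text{ on }\{\zeta=\eta_jz\}.$$
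The solutions are uniformly bounded and holomorphic in a fixed neighborhood of the origin.

Let $\mathcal B$ be a small coordinate ball. Since $U_1$ has zero Cauchy data on $\Sigma_1$,
$$P(\Phi-1_KU_1)=0\quad\text{in the connected set }\mathcal B\setminus\Sigma_2 .$$
On $\mathcal B\setminus\overline K$ this function equals $\Phi$. By accessibility and (P), $\Phi$ is small near each point of $\{0\}\times(\mathcal B\setminus\overline K)$. By (P) again, $\Phi-U_1$ is small near each point of $\{0\}\times(\mathcal B\cap K)$.

The same holds for $\Phi-U_2$, and hence for $U_1-U_2$. This difference is holomorphic in a full neighborhood of the origin. By (P), $U_1-U_2$ is small near the origin.

**Step 2: a recursion for Taylor coefficients.** After a dilation, all coefficients and the functions $\Psi,U_1,U_2$ are uniformly bounded and holomorphic on the polydisc of radius $3$ in $(z,\zeta,w)$, and $U_1-U_2$ is small there. Let $\|f\|_*$ be the sum of the moduli of the Taylor coefficients of $f$. This norm is submultiplicative, and $\varepsilon=\|U_1-U_2\|_*$ is small.

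Give $z$ and $\zeta$ weight $2$, and give each coordinate of $w$ weight $1$. After multiplication by constants, the equations become
$$(\partial_z\partial_\zeta+P')U_j=b\ell\Psi,\qquad(\partial_z\partial_\zeta+Q')\Psi=0 .$$
The operator $\partial_z\partial_\zeta$ lowers weights by $4$. The second order operators $P',Q'$ lower them by at most $3$, because their coefficients of $\partial_z^2$, $\partial_z\partial_\zeta$ and $\partial_\zeta^2$ vanish at the origin.

Let $\mu=4+2(m_1+m_2)$. Write $f^{[N]}$ for the part of $f$ of weight $N$, which is zero if $N<0$. Put
$$Y_N=\sum_{l\le N}\big(\|\Psi^{[l]}\|_*+\|U_1^{[l+\mu]}\|_*+\|U_2^{[l+\mu]}\|_*\big).$$
Then $Y_{-\mu-1}=0$. We claim that
$$Y_N\le C(N+\mu+1)^2\,(Y_{N-1}+\varepsilon)\qquad(N\ge-\mu).\tag{6.1}$$

Call a polynomial *controlled* if its norm $\|\cdot\|_*$ is bounded by the right side of (6.1), with a constant independent of $N$. Put $\psi=\Psi^{[N]}$ and $u_j=U_j^{[N+\mu]}$. Taking homogeneous parts of the equations shows that $\partial_z\partial_\zeta\psi$ is controlled, and that
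$$\partial_z\partial_\zeta u_j=b(0)\ell\psi+f_j\quad\text{with }f_j\text{ controlled}.$$
The first derivatives of $u_1-u_2$ are controlled as well. The zero Cauchy data pass to homogeneous parts, so
$$\partial_zu_j=\int_{\eta_jz}^{\zeta}\big(b(0)\ell\psi+f_j\big)(z,\zeta')\,d\zeta',\qquad \partial_\zeta u_j=\int_{\bar\eta_j\zeta}^{z}\big(b(0)\ell\psi+f_j\big)(z',\zeta)\,dz'.\tag{6.2}$$
Since $|\eta_j|=1$, these integral operators have norm at most $2$ for $\|\cdot\|_*$.

The monomials of $\psi$ divisible by $z\zeta$ form a controlled polynomial, because $\partial_z\partial_\zeta\psi$ is controlled. Write the remaining part as
$$\psi_0=g_0(w)+\sum_{k\ge1}\big(g_k(w)z^k+h_k(w)\zeta^k\big).$$
Subtracting the cases $j=1,2$ of (6.2) shows that
$$\int_z^{\eta z}\ell\psi_0\,d\zeta'\qquad\text{and}\qquad\int_\zeta^{\bar\eta\zeta}\ell\psi_0\,dz'$$
are controlled. Parametrize the two segments. Up to fixed nonzero factors, these integrals equal
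$$z^{m_1+m_2+1}\Big(g_0+\sum_{k\ge1}(g_k+\theta_kh_k)z^k\Big),\qquad \zeta^{m_1+m_2+1}\Big(g_0+\sum_{k\ge1}(h_k+\bar\theta_kg_k)\zeta^k\Big).$$
Here
$$\theta_k=\int_0^1(1-t+t\eta)^k\,d\varpi(t),$$
and $\varpi$ is the probability measure proportional to $t^{m_1}(1-t)^{m_2}\,dt$.

The open chord from $1$ to $\eta$ lies inside the unit disc. Hence
$$\sup_{k\ge1}|\theta_k|\le\int_0^1|1-t+t\eta|\,d\varpi(t)<1 .$$
The $2\times2$ systems for $(g_k,h_k)$ are thus uniformly invertible. So $\psi_0$ and $\psi$ are controlled.

Since $u_j$ vanishes at $z=\zeta=0$, we have $\|u_j\|_*\le\|\partial_zu_j\|_*+\|\partial_\zeta u_j\|_*$. By (6.2), $u_j$ is controlled too. This proves (6.1).

**Step 3: truncation.** Iterating (6.1) gives $Y_N\le N^{CN}\varepsilon$ for $N\ge2$. Monomials of weight greater than $N$ have degree greater than $N/2$. So Cauchy's estimates give
$$\|\Psi\|_*\le N^{CN}\varepsilon+C2^{-N/2}.$$
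If $\varepsilon\le e^{-L}$ with $L$ large, take $N=\lfloor c'L/\log L\rfloor$ with $c'$ small. Then $\|\Psi\|_*\le Ce^{-cL/\log L}$. Thus $\Psi$ is small near the origin. ∎

**Proof of Theorem D.** The adjoint system for $\varphi=(\phi_1,\dots,\phi_n)$ is
$$\partial_t\phi_j=\kappa_j\Delta\phi_j+a_j\phi_{j+1},$$
with no coupling term for $j=n$. The observation is $\phi_1|_\omega$. The generator is a bounded perturbation of a negative self-adjoint operator, so Section 2.2 applies with $M=C\|\varphi(0)\|$. The transformed equations are
$$(\kappa_j\Delta+\partial_s^2)\Phi_j=-a_j\Phi_{j+1}.$$

Accessibility implies $x^{j-1}\notin\operatorname{supp}a_j$. So each $\Phi_j$ solves a homogeneous equation near $x^{j-1}$. In particular $\Phi_1$ is small near $(0,x^0)$, by (R) and (P). By Proposition 6.1 and induction, $\Phi_j$ is small near $(0,x^{j-1})$ for every $j$.

Let $\mathcal B_j$ be a small ball around $x^{j-1}$, and let $\Theta$ be the right side of (2.2). Lemma 2.1 gives
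$$\sum_j\|\phi_j(t_0)\|_{L^2(\mathcal B_j)}\le\Theta\qquad(t_0\in I_\tau).$$
Apply (1.2) to $\phi_n,\phi_{n-1},\dots,\phi_1$ in turn, on intervals of length $\tau/(3n)$. We obtain
$$\|\phi_j(t)\|\le e^{C/\tau}\Theta\qquad\text{for }\ \frac\tau3+\frac{(n+1-j)\tau}{3n}\le t\le\frac{2\tau}3 .$$
Hence $\|\varphi(\tau)\|\le C\|\varphi(2\tau/3)\|\le e^{C/\tau}\Theta$. This is (2.3) for $E=\|\varphi\|$. For $T\le1$, Lemma 2.2 gives
$$\|\varphi(T)\|\le\exp(C_\sigma T^{-\sigma})\|\phi_1\|_{L^2((0,T)\times\omega)}.$$
The theorem follows by duality. ∎

**Proof of Theorem E.** Let $\psi(t)=e^{t\Delta}y^0$, and let $\phi$ solve
$$-\partial_t\phi-\Delta\phi=a\psi,\qquad\phi(T)=0 .$$
Integration by parts gives
$$J'(0)=\int_0^T\!\!\int_\Omega(f+1_\omega u)\,\phi .\tag{6.3}$$
We can write
$$\phi(t)=F(t)-e^{(T-t)\Delta}F(T),\qquad F(t)=\int_0^\infty e^{r\Delta}\big(a\psi(t+r)\big)\,dr .$$
So $(\phi,\psi)$ is holomorphic in the strip $t_1<\operatorname{Re}t<T$, and is bounded there by $C\|\psi(t_1)\|$. Section 2.2 therefore applies on each window $[t_1,t_1+\tau]\subset[0,T]$, with $M=C\|\psi(t_1)\|$ and observation $\phi|_\omega$.

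The transformed system is
$$(\Delta-\partial_s^2)\Phi=-a\Psi,\qquad(\Delta+\partial_s^2)\Psi=0 .$$
Proposition 6.1, Lemma 2.1 and (1.2) give (2.3) with $E=\|\psi\|$ and $\varepsilon=\|\phi\|_{L^2((0,T)\times\omega)}$.

Fix $\sigma'\in(1,\sigma)$. Apply Lemma 2.2 on $[0,\min(t,1)]$, and use that $\|\psi\|$ is nonincreasing. With constants now depending on $T$, we get
$$\|\phi(t)\|\le C\|\psi(t)\|\le\exp(Ct^{-\sigma'})\,\varepsilon\qquad(0<t\le T).$$
The hypothesis on $f$ then gives
$$\Big|\int_0^T\!\!\int_\Omega f\phi\Big|\le C_f\|\phi\|_{L^2((0,T)\times\omega)}.$$
By the Hahn–Banach theorem, some $u\in L^2$ makes (6.3) vanish for every $y^0$. ∎

## 7. Proof of Theorem F

Let $r=|x|$ and $\psi_k=\sin(kr)/r$. Then $-\Delta\psi_k=k^2\psi_k$, and $\|\psi_k\|$ does not depend on $k$. For $\mu\in\{\kappa,-1\}$ and $0<R'<\pi$, solve
$$h''+\mu k^2h=-1_{(0,R')}\sin kr,\qquad h=0\ \text{ on }[R',\pi].$$
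Variation of constants shows that $h(0)=0$ exactly when $X=kR'$ is a zero of
$$\frac{\sin((\sqrt\kappa-1)X)}{\sqrt\kappa-1}-\frac{\sin((\sqrt\kappa+1)X)}{\sqrt\kappa+1}\qquad(\mu=\kappa),$$
or of
$$\cosh X\sin X-\sinh X\cos X\qquad(\mu=-1).$$
Each function has a zero in every interval of some fixed length. For such a radius $R'$, we have $|h|\le C$. This follows from variation of constants if $\mu=\kappa$, and from the maximum principle if $\mu=-1$.

For each $\mu$, consider the set of $R$ such that, for infinitely many $k$, one of these radii satisfies $|R-R'|<e^{-k^3}$. It is a dense $G_\delta$. Take $R$ in both sets. Along the corresponding values of $k$, the functions $g_k=h/r\in H^2\cap H_0^1$ are bounded in $L^2$ and satisfy
$$\|(\Delta+\mu k^2)g_k+1_O\psi_k\|+\|g_k\|_{L^2(\omega)}\le Ce^{-k^3/2}.\tag{7.1}$$

**Part 1.** Take $\mu=\kappa$. By (7.1), the adjoint solution with initial value $(g_k,\psi_k)$ equals
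$$e^{-\kappa k^2t}(g_k,\psi_k)+O(e^{-k^3/2}).$$
Its observation is $O(e^{-k^3/2})$, while its norm at time $T$ is at least $ce^{-\kappa k^2T}$. So observability fails for every $T$.

Suppose now that an adjoint eigenfunction $(\phi,\psi)$ has $\phi=0$ in $\omega$. Then $\psi\ne0$, since otherwise $\phi$ would be a Laplace eigenfunction vanishing on an open set. Thus $-\Delta\psi=\lambda\psi$ for a Dirichlet eigenvalue $\lambda$, and
$$(\Delta+\kappa\lambda)\phi=-1_O\psi .$$
Let $j_l(\sqrt\lambda r)Y_l$ be a nonzero term in the spherical harmonic expansion of $\psi$, where $j_l$ is the spherical Bessel function. Since $\phi$ has compact support, testing against $j_l(\sqrt{\kappa\lambda}\,r)\overline{Y_l}$ gives
$$\int_0^Rj_l(\sqrt\lambda\,r)\,j_l(\sqrt{\kappa\lambda}\,r)\,r^2\,dr=0 .$$
As $(\lambda,l)$ varies, this holds for only countably many $R$. We remove them, and the test then holds.

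**Part 2.** Take $\mu=-1$ and $y^0=\psi_k$. By (7.1), the function $\phi$ in (6.3) is
$$\phi_k(t)=e^{-k^2t}g_k-e^{-k^2T}e^{(T-t)\Delta}g_k+O(e^{-k^3/2}).$$
Also $2k^2\langle g_k,\psi_k\rangle=\int_{|x|<R'}\psi_k^2\ge c$, so $\|g_k\|\ge ck^{-2}$. For large $k$, it follows that
$$\|\phi_k\|_{L^2((0,T)\times\omega)}\le Ce^{-k^2T},\qquad\|\phi_k\|_{L^2((T/4,T/2)\times\Omega)}\ge ck^{-2}e^{-k^2T/2}.$$

Suppose that every $f\in L^2((T/4,T/2)\times\Omega)$ had an insensitizing control. By (6.3) and the first bound, $e^{k^2T}\iint f\phi_k$ would be bounded in $k$ for each such $f$. The Banach–Steinhaus theorem then contradicts the second bound. ∎
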